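# The on-shell $g-2$ in Quantum Electrodynamics with cutoff: convexity, subharmonicity and the Schwinger formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schwinger's value $\alpha/2\pi$ for the anomalous gyromagnetic factor is the first term of a series which is believed to diverge, in a theory which is believed not to exist without a cutoff. The available non-perturbative results on $g-2$ require a heavy boson and a cutoff below the inverse coupling, and they replace the mass shell by a Taylor polynomial at zero momentum. We consider four-dimensional Euclidean QED with a massless photon and dynamical fermions, with ultraviolet cutoff and spatial size as large as $\exp(\alpha^{-\theta})$ in units of the electron mass. The electron energy in a uniform magnetic field is defined by the decay rate of a gauge invariant correlation, at infinite time and fixed $\alpha$. We prove that it equals its one-loop value up to $O(\alpha^{1+2\theta})$. The formulas of Weisskopf for the mass and of Schwinger for $g-2$ follow.

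## 1 Introduction and main results

### 1.1 The anomalous gyromagnetic factor

Place an electron in a uniform magnetic field, and let $b$ be the product of field and charge. In the lowest Landau level the orbital and spin energies cancel when $g=2$. The anomaly $\mathfrak a=(g-2)/2$ is therefore read from the lowest energy,
$$E(b)\simeq E(0)-\mathfrak a\,\frac{b}{2E(0)}.\tag{1}$$
Schwinger [3] found $\mathfrak a=\alpha/2\pi$ at one loop, and Luttinger [4] derived this value from (1). The one-loop energy at arbitrary $b$ is due to Demeur and Jancovici [5], and the logarithmic divergence of $E(0)$ to Weisskopf [6].

QED is renormalizable to all orders [7], but its series is not expected to converge, nor its continuum limit to be interacting. To justify a truncation, one should keep a large cutoff and bound the error in the resulting theory.

Mastropietro and Bianchessi [1], following the announcement [2], did this for the neutral weak contribution and recovered the Jackiw–Weinberg formula. Their boson has a large mass $M$, their cutoff is below $M/\lambda$, where $\lambda$ is the coupling, and their $g-2$ is a Maclaurin polynomial built from the Euclidean vertex. They leave open the case of exponentially large cutoffs, even for massive QED$_4$, and that of a massless photon.

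Other constructive work on QED treats the infrared flow of the photon at fixed cutoff [8], ultraviolet stability in three dimensions [9] and the massive two-dimensional model [10]. It does not concern the energy levels of the four-dimensional electron.

Here we treat a massless photon and a stretched exponential cutoff, and we work on the mass shell. The last point cannot be reached by expanding correlations at fixed distances, because time must tend to infinity at fixed $\alpha$.

### 1.2 The regularized model

Let $m>0$ be the bare mass and $\lambda=\sqrt{4\pi\alpha}$ the bare charge. After integration of the fermions, the photon field has distribution
$$\mathbb P(dA)=Z^{-1}\exp\left(-\tfrac12\|A\|^2-U(A)\right)dA,\tag{2}$$
with the following definitions.

- Spacetime is $\mathbb T=(\mathbb R/T\mathbb Z)\times(\mathbb R/L\mathbb Z)^3$, with volume $V=TL^3$ and time coordinate $x_0$.
- $A$ belongs to the space $\mathcal H$ of real vector fields on $\mathbb T$ with Fourier modes $|k|\le\Lambda$, $\vec k\ne0$. The norm is $\|A\|^2=\int_{\mathbb T}|\partial A|^2$. This is the Feynman gauge, with spatial zero modes removed as in [11].
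- The external potential is $bJ$, where $J=\frac12(0,-x_2,x_1,0)$ and $bL^2\in2\pi\mathbb Z$.
- The $\gamma_\rho$ are Hermitian Euclidean Dirac matrices. For a real vector field $a$ we set $D_a=\gamma\cdot(\partial+ia)$ and $H_a=\gamma_5(D_a+m)$. Then $H_a$ is self-adjoint and $H_a^2\ge m^2$.
- The loops of $n_f\ge1$ identical fermion species are regularized by a gauge invariant cutoff of proper time type:
$$U(A)=n_f\int_{1/\Lambda}^\infty\frac{d\ell}{\ell}\int_{\mathbb T}dx\ \operatorname{tr}\phi(\ell H_{\lambda A+bJ})(x,x).\tag{3}$$
Here $H$ acts on $\mathbb R^4$, with $A$ extended periodically. The even Schwartz function $\phi$ satisfies $\phi(0)=1$, $0\le\phi(t)\le Ce^{-c\sqrt{|t|}}$ and $\operatorname{supp}\hat\phi\subset[-1,1]$. The squared Fourier transform of a suitable Gevrey bump is an example. Since
$$\int_{1/\Lambda}^\infty\phi(\ell t)\frac{d\ell}{\ell}=-\log|t/\Lambda|+\text{const}+O(t^2/\Lambda^2),$$
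$e^{-U}$ regularizes $\det(D+m)^{n_f}$.
- The propagator in the field $A$ is $G_A=(D_{\lambda A+bJ}+m)^{-1}$. It acts on $\mathbb R\times(\mathbb R/L\mathbb Z)^3$ with magnetic periodic boundary conditions.

### 1.3 The gyromagnetic factor on the mass shell

Gauge invariant states are neutral, so we measure the energy of a pair. Let
$$\mathcal C_T(b)=\int\mathbb P(dA)\int_{0\le x_0-T/2\le1}\!\!dx\int_{-1\le y_0\le0}\!\!dy\ \operatorname{tr}\,G_A(x,y)G_A(x,y)^*.\tag{4}$$
For $n_f\ge2$ this is, up to sign, the two-point function of $\bar\psi_1\gamma_5\psi_2$. For $n_f=1$ it is the pseudoscalar two-point function without its annihilation term.

A pair of energy $2E$ travelling for a time $T/2$ contributes $e^{-ET}$. We therefore let $E(b)$ be **any limit point of $-T^{-1}\log\mathcal C_T(b)$ as $T\to\infty$, with all other parameters fixed**. The binding energy of the pair is expected to be of order $\alpha^2m$ up to logarithms, which is below our accuracy. Following (1), we define
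$$\mathfrak a(b)=2E(0)\,\frac{E(0)-E(b)}{b}.$$
Finally, set
$$\mathcal E(b)=\int_0^\infty\frac{ds}{s}\int_0^1du\ e^{-us}\left[\frac{1+ue^{-2bs}}{1-u+u\frac{1-e^{-2bs}}{2bs}}-1-u\right].\tag{5}$$

**Theorem 1.** There are an absolute constant $\theta>0$ and constants $\alpha_0,C>0$, depending only on $\phi$ and $n_f$, with the following property. If
$$\alpha\le\alpha_0,\qquad \Lambda/m,\ mL\in[\alpha^{-1},\exp(\alpha^{-\theta})],\qquad \alpha^\theta\le b/m^2\le1,$$
then
$$\left|\frac{E(0)}m-1-\frac{3\alpha}{2\pi}\log\frac\Lambda m\right|\le C\alpha,\qquad \left|\frac{E(b)-E(0)}m-\frac{\alpha}{2\pi}\mathcal E\Big(\frac b{m^2}\Big)\right|\le\alpha^{1+2\theta},\tag{6}$$
and
$$\mathfrak a(b)=\frac{\alpha}{2\pi}(1+\mathcal R),\qquad|\mathcal R|\le C\frac{b}{m^2}\log\frac{2m^2}{b}.\tag{7}$$

For $b$ of order $\alpha^\theta m^2$, the remainder tends to zero with $\alpha$, uniformly in the allowed $\Lambda$ and $L$.

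### 1.4 Sketch of the proof

We first study the Dirac operator in any symmetric, strongly log-concave field. We construct a matrix function $\omega\approx1$ which is almost a zero mode. Writing spinors as $\omega g$ turns the interaction into a small perturbation, on all scales at once. The idea of bounding such a corrector through its sensitivity to the field comes from stochastic homogenization [12]. A related use of concentration for resolvents appears in [13].

The measure (2) is not known to be log-concave. However, finite propagation speed, used as in [14], splits $U$ into local nonnegative terms. These lie above a tangent parabola at typical fields, however large the increment. The action is therefore extremely close to its convex envelope, and no large field expansion is needed.

A Schur complement argument then shows that $G_A$ decays at least at the one-loop rate, also for complex charge. The opposite inequality is the delicate one, because cancellations could make the decay faster. We obtain it by a version of Herman's subharmonicity argument [15], applied to the charge and anchored at charge zero.

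### 1.5 Open problems and remarks

We do not take $L\to\infty$ or $b\to0$ at fixed $\alpha$, and we do not prove that the limit point $E(b)$ is unique. The regularization is not claimed to be reflection positive, so $E$ is a decay rate and not an eigenvalue. Our constants do not reach $\alpha=1/137$. The coefficient of $\alpha^2$ would require control of the bound states of the pair. Chiral couplings, which are allowed in [1], are not covered.

Section 2 constructs the corrector and Section 3 treats the determinant. Section 4 bounds the resolvent near the mass shell, and Section 5 proves Theorem 1. The one-loop integrals are in Appendix A.

**Conventions.** We set $m=1$ and allow $b=0$. The time $T$ is large depending on all other parameters. Put
$$\mathfrak l=\alpha^{-\theta},\quad N=e^{\mathfrak l},\quad\eta=\lambda^2\mathfrak l^{-4},\quad\kappa=\lambda^{1/8},\quad\kappa'=\kappa^{1/20}.$$
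We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\mathfrak l^kY$ for an absolute $k$. Only finitely many $k$ occur. We choose $\theta$ so that $\mathfrak l^k\kappa'^{1/2}\to0$ for all of them, and then choose $\alpha_0$.

A quantity is *negligible*, and is denoted by $\varepsilon$, if it is at most $e^{-c\mathfrak l^2}$. It remains negligible when multiplied by a fixed power of $N$. Balls are denoted by $\mathcal B(x,r)$ and Schatten classes by $S^p$.

## 2 The Dirac operator in a concentrated field

### 2.1 Admissible measures

A probability measure $\nu$ on $\mathcal H$ is *admissible* if

- its density is $\exp(-\frac14\|A\|^2-F(A))$ with $F$ convex;
- it is invariant under translations and under the inversion $A(x)\mapsto-A(-x)$.

The free Gaussian measure, with expectation $\mathbb E_0$, is admissible. An admissible measure obeys a logarithmic Sobolev inequality with an absolute constant. Hence [17], for $p\ge2$ and $\nu(\mathcal X)\ge\frac12$,
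$$\|F-\nu F\|_p\le C\sqrt p\,\big\||\nabla_AF|\big\|_p,\qquad\nu\big(e^{c\operatorname{dist}(A,\mathcal X)^2}\big)\le C.\tag{8}$$

Let $Y$ be a random function on at most $N^{300}$ unit cubes of dimension at most $8$. Morrey's inequality on cubes of side $N^{-3}$ gives, for $p\ge\mathfrak l^2$,
$$\|\sup|Y|\|_p\le C\sup_x\big(\|Y(x)\|_p+N^{-3}\|\partial Y(x)\|_p\big).\tag{9}$$
If $Y$ is stationary with frequencies below $N^2$, Bernstein's inequality lets us drop the last term.

For a time interval $I$ and $B\in\mathcal H$, define
$$\|B\|_I^2=\int_{x_0\in I}\big(|\partial B|^2+N^{-2}|\partial^2B|^2\big).$$
For disjoint intervals in one period, $\sum\|B\|_I^2\le2\|B\|^2$. Since $L^{-2}\sum_{k_1,k_2}|\vec k|^{-2}\le C\mathfrak l$, the Cauchy–Schwarz inequality gives, at each time,
$$\int_0^L|B(x)|^2dx_3\le C\mathfrak l\int|\partial B|^2d^3x.\tag{10}$$

Let $q=4+1/\mathfrak l$. On a unit ball, interpolation between the Sobolev bounds in $L^4$ and $L^8$ gives
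$$\|B\|_q\le C(\|B\|_2+\|\partial B\|_2+N^{-1}\|\partial^2B\|_2).$$
Suppose $r\le2\mathfrak l$ and $x_0\in I$ is at distance at least $r+1$ from the ends of $I$. With (10) we obtain
$$\|B\|^2_{L^q(\mathcal B(x,r))}+\int_0^L\|B\|^2_{L^q(\mathcal B(x,r))}dx_3\prec\|B\|_I^2.\tag{11}$$
Sobolev's inequality in time and Bernstein's in space also give $|B(x)|\le CN\|B\|_I$.

### 2.2 The corrector

Let $\mathsf u$ be the fundamental solution of the Laplacian, cut off smoothly and radially inside the unit ball. Then $\Delta\mathsf u=\delta-\mathsf r$ with $\mathsf r\in C_c^\infty$. Put $\mathsf s=D_0\mathsf u$. As convolution operators,
$$D_0\mathsf s=\mathsf sD_0=1-\mathsf r.$$
By Calderón–Zygmund theory, $\mathsf s:L^q\to W^{1,q}$ has norm at most $C$. Define
$$\omega_0=1,\qquad\omega_j=-i\,\mathsf s(\gamma\cdot A\,\omega_{j-1}),\qquad\xi_j=i\,\mathsf r(\gamma\cdot A\,\omega_{j-1}).$$
Then $D_0\omega_j+i\gamma\cdot A\,\omega_{j-1}=\xi_j$.

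The kernel $\mathsf s$ is odd, so inversion maps $\omega_j(x)$ to $\omega_j(-x)$. Thus, for admissible $\nu$ and $j\ge1$,
$$\nu(\gamma\cdot A\,\omega_{j-1})=0,\qquad\nu(\omega_j)=\nu(\xi_j)=0.\tag{12}$$

**Lemma 1.** Suppose that $|\omega_i|+|\xi_i|\le a_i$ on $\mathcal B(x,j+1)$ for $1\le i<j$. The derivatives in a direction $B$ satisfy
$$|\dot\omega_j(x)|+|\dot\xi_j(x)|\le C\mathfrak l\,\|B\|_{L^q(\mathcal B(x,j+1))}\sum_{k\ge0}C^k\sum_{\substack{i_1+\dots+i_k=j-1\\ i_1,\dots,i_k\ge1}}a_{i_1}\cdots a_{i_k}.\tag{13}$$

*Proof.* Use the formal series $\omega=\sum z^j\omega_j$ and $\xi=\sum z^j\xi_j$, and write $\dot\omega=\omega g$. Since $iz\gamma\cdot A\,\omega=\xi-D_0\omega$, the derivative of $iz\gamma\cdot A\,\omega$ equals $f-D_0((\omega-1)g)$, where
$$f=iz\gamma\cdot B\,\omega+\xi g+\gamma_\rho(\omega-1)\partial_\rho g.$$
Applying $-\mathsf s$ and $\mathsf r$ gives
$$g=-\mathsf sf-\mathsf r((\omega-1)g),\qquad\dot\xi=\mathsf rf-\mathsf rD_0((\omega-1)g).$$
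The field $A$ no longer appears explicitly. Let $y_i$ be the $W^{1,q}$ norm of the coefficient $g_i$ on $\mathcal B(x,j+1-i)$. The kernels have range one, so
$$y_i\le C\Big(a_{i-1}\|B\|_q+\sum_{1\le i'<i}a_{i'}y_{i-i'}\Big),\qquad a_0=1.$$
Iterate this inequality and use Morrey's bound $|g_i(x)|\le C\mathfrak l\,y_i$. ∎

Let $j_*=\lceil\mathfrak l\rceil$, and let $\beta$ be a sufficiently large absolute power of $\mathfrak l$. Consider the condition
$$|A|\le N^2,\qquad|\omega_j|+|\xi_j|\le4\beta^{2j-1}\quad(1\le j\le j_*).\tag{R1}$$

**Lemma 2.** Let $\nu$ be admissible and $|I|\le N^{100}$. Outside a set of negligible probability, every field $A+B$ with $\|B\|_I\le\mathfrak l^4$ satisfies (R1) at all times in $I$ at distance at least $\mathfrak l^3$ from its ends.

*Proof.* If $a_i\le4\beta^{2i-1}$, the double sum in (13) is at most
$$\beta^{2j-2}\sum_k(4Cj_*/\beta)^k\le2\beta^{2j-2}.$$

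Let $p=\mathfrak l^4$. We claim that $\sup(|\omega_j|+|\xi_j|)$, taken over any $N^{300}$ unit cubes, has $L^{p/j}(\nu)$ norm at most $\beta^{2j-1}$. Assume this for smaller indices. By (8), (11), (12), (13) and Hölder's inequality, the $L^{p/j}$ norm at one point is $O_\prec(\beta^{2j-2})$, with an exponent independent of $\beta$ and $j$. Now (9) proves the claim if $\beta$ is large enough.

By Markov's inequality, outside a negligible set we have $|\omega_j|+|\xi_j|\le2\beta^{2j-1}$ on the slab $x_0\in I$. Likewise $|A|\le N^2/2$ there.

Finally, integrate (13) along $A+sB$, inductively in $j$, shrinking the interval by $j_*+2$ at each end at every step. The change in $\omega_j$ and $\xi_j$ is $O_\prec(\mathfrak l^4\beta^{2j-2})$, hence at most $\beta^{2j-1}$. ∎

From now on $z$ is a complex charge with $|z|\le3\lambda$, and
$$\omega=\sum_{j\le j_*}z^j\omega_j,\qquad\xi=(D_0+iz\gamma\cdot A)\omega=\sum_{1\le j\le j_*}z^j\xi_j+iz^{j_*+1}\gamma\cdot A\,\omega_{j_*}.$$
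Where (R1) holds,
$$\omega=1+z\omega_1+z^2\omega_2+O_\prec(\lambda^3),\qquad\xi=z\xi_1+z^2\xi_2+O_\prec(\lambda^3).\tag{14}$$

Set $\nabla=\partial+ibJ$, $\mathsf D=\gamma\cdot\nabla$ and
$$\mathcal P_\mu=e^{\mu x_0}(\mathsf D+1)e^{-\mu x_0}=\mathsf D+1-\mu\gamma_0.$$
We have $\mathsf D^2=\nabla^2+b\Sigma$, with $\Sigma=i\gamma_1\gamma_2$. The magnetic $H^1$ norm $\|g\|+\|\nabla g\|$ is therefore equivalent to $\|\mathcal P_0g\|$. The product rule gives
$$(\mathcal P_\mu+iz\gamma\cdot A)\,\omega=\mathcal P_\mu+\mathcal W,\qquad\mathcal W=\gamma_\rho(\omega-1)(\nabla_\rho-\mu\delta_{\rho0})+(\omega-1)+\xi.\tag{15}$$
Where (R1) holds, the coefficients of $\mathcal W$ are $O_\prec(\lambda)$ for $|\mu|\le2$.

## 3 The fermion determinant

### 3.1 Local terms

We rewrite (3) as
$$U=n_f\int_{1/\Lambda}^\infty\frac{d\ell}\ell\int_{\mathbb T}\frac{dy}{|\mathcal B(y,\ell)|}\,u_{\ell,y}(\lambda A+bJ),\qquad u_{\ell,y}(a)=\operatorname{Tr}1_{\mathcal B(y,\ell)}\phi(\ell H_a)\ge0.\tag{16}$$
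The group $e^{itH_a}$ propagates at unit speed [18]. Hence $u_{\ell,y}$ depends only on $a$ in $\mathcal B(y,2\ell)$. By gauge invariance it is unchanged when a constant is added to $a$.

Put $|v|_{\ell,y}=\|\partial v\|_{L^2(\mathcal B(y,3\ell))}$. We call $(\ell,y)$ *good* for $A$ if $\ell\le\mathfrak l^5$ and (R1) holds on $\mathcal B(y,4\ell)$.

**Lemma 3.** For every smooth real $a$,
$$u_{\ell,y}(a)\le C\Big(1+\ell+\ell^2\sup_{\mathcal B(y,3\ell)}|\partial a|\Big)^5e^{-c\sqrt\ell}.\tag{17}$$
Suppose $(\ell,y)$ is good and $a=\lambda A+bJ$. Then $u(a)\prec1$, and there is a linear functional $u'(v)\prec|v|_{\ell,y}$ such that
$$u(a+v)-u(a)-u'(v)\prec|v|_{\ell,y}^2\quad\text{whenever }|v|_{\ell,y}\le r_0.\tag{18}$$
Here $r_0$ is a fixed negative power of $\mathfrak l$.

*Proof.* Let $\mathsf R=(\ell H_a+i)^{-1}$ and $\phi_j(t)=(t+i)^j\phi(t)$. Choose a smooth cutoff $\chi$ equal to $1$ on $\mathcal B(y,2\ell)$ and supported in $\mathcal B(y,3\ell)$. The range of each $\phi_j(\ell H_a)1_{\mathcal B(y,\ell)}$ is supported where $\chi=1$. Therefore
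$$u=\operatorname{Tr}\big[(\chi\mathsf R)^5\phi_5(\ell H_a)1_{\mathcal B(y,\ell)}\big].\tag{19}$$

In a ball of radius $4\ell$, the embedding of $H_0^1$, with the Dirichlet norm, into $L^2$ has singular values $O(\ell j^{-1/4})$. Its $S^5$ norm is thus $O(\ell)$. After subtracting $a(y)$ from $a$,
$$\ell\|\partial(\chi\mathsf Rw)\|\le C(1+\ell+\ell^2\sup|\partial a|)\|w\|.$$
Since $|H_a|\ge1$, we also have $\|\phi_5(\ell H_a)\|\le Ce^{-c\sqrt\ell}$. This proves (17).

In the good case, take $\chi'=1$ on $\mathcal B(y,3\ell)$, supported in $\mathcal B(y,4\ell)$, and write $\chi'\mathsf Rw=\omega g$ with $z=\lambda$. By (15),
$$\|g\|_{H^1}\le C\|H_a\omega g\|\le C\|w\|/\ell.$$
After centering $J$ at $y$, this gives $\|\partial g\|\prec\|w\|/\ell$. Consequently
$$\|\chi'\mathsf R\|_{S^5}\prec1,\qquad\|\chi'\mathsf R\|_{L^2\to L^4}\prec1/\ell.$$

We may replace $v$ by $\chi(v-\bar v)$, where $\bar v$ is its mean on $\mathcal B(y,3\ell)$. This field has $L^4$ norm at most $C|v|_{\ell,y}$. The corresponding perturbation $W$ of $\ell H_a$ thus obeys $\|W\mathsf R\|\prec|v|_{\ell,y}$.

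For $|v|_{\ell,y}\le r_0$, the Neumann series bounds the first two derivatives of $\chi\mathsf R$ in $S^5$, along the segment from $a$ to $a+v$. The Helffer–Sjöstrand formula bounds those of $\phi_5(\ell H)$ in operator norm. In both cases the $j$-th derivative is $O_\prec(|v|^j_{\ell,y})$. Insert these bounds in (19). ∎

In particular $U$ is finite and continuous, with polynomial growth, so (2) is well defined. It is invariant under translations, which change $J$ by a constant. It is also invariant under inversion, which is implemented by $f(x)\mapsto\gamma_5f(-x)$.

Let $\mathcal D(A)$ be the part of (16) coming from pairs that are not good. Let $U'_A(B)$ be the integral of $u'(\lambda B)$ over the good pairs, with the weight in (16). By Lemma 2 and (17),
$$\nu(\mathcal D)\le\varepsilon V\quad\text{for every admissible }\nu.\tag{20}$$
By Cauchy–Schwarz, $U'_A(B)\prec\Lambda^2V^{1/2}\|B\|$.

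**Lemma 4.** For all $A,B\in\mathcal H$,
$$U(A+B)\ge U(A)-\mathcal D(A)+U'_A(B)-\tfrac\lambda2\|B\|^2.\tag{21}$$
Now let $A$ have an admissible law and let $B=sX$, $|s|\le N^{-3}$. Here $X$ is either $A$ or an independent standard Gaussian vector in a translation invariant subspace of $\mathcal H$. Then
$$\mathbb E\big[U(A+B)-U(A)-U'_A(B)\big]\le\tfrac\lambda2\mathbb E\|B\|^2+\varepsilon V.\tag{22}$$

*Proof.* For a good pair and *every* $v$,
$$u(a+v)\ge u(a)+u'(v)-\mathfrak l^k|v|^2_{\ell,y}.$$
For $|v|_{\ell,y}\le r_0$ this is (18). For larger $v$ the right side is negative if $k$ is large, while the left side is nonnegative. For the other pairs we use only $u\ge0$.

Integration in $y$ turns $|B|^2_{\ell,y}/|\mathcal B(y,\ell)|$ into $81\|B\|^2$. Integration in $\ell$ costs a factor $C\mathfrak l$. Since $\lambda^2\mathfrak l^{k+2}\ll\lambda$, we get (21).

In the setting of (22), for $\ell\le\mathfrak l^5$, inequality (8) shows that $|\lambda B|_{\ell,y}\le r_0$ outside a negligible set. Use (18) when this holds and the pair is good. Otherwise use (17) and Cauchy–Schwarz. ∎

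### 3.2 The convex envelope

Let $\tilde U+\frac\lambda2\|A\|^2$ be the convex envelope of $U+\frac\lambda2\|A\|^2$. Define
$$\tilde{\mathbb P}(dA)=\tilde Z^{-1}e^{-\frac12\|A\|^2-\tilde U(A)}dA,$$
with expectation $\tilde{\mathbb E}$. The envelope inherits the symmetries of $U$, so $\tilde{\mathbb P}$ is admissible. Inequality (21) supplies an affine minorant of $U+\frac\lambda2\|\cdot\|^2$ at each point $A$. Hence
$$0\le U-\tilde U\le\mathcal D.\tag{23}$$

**Theorem 2.**

(a) $d\mathbb P/d\tilde{\mathbb P}\le e^{\varepsilon V}$.

(b) For $1\le s\le1+N^{-20}$, the law of $sA$ under $\tilde{\mathbb P}$ has relative entropy at most $N^{-10}T$ with respect to $\mathbb P$.

(c) If $F,F'$ are matrix entries of $\omega_1$ or $\xi_1$, then $(\tilde{\mathbb E}-\mathbb E_0)\,F(x)F'(x')\prec\lambda$.

*Proof.* (a) Jensen's inequality, (20) and (23) give $\tilde Ze^{-\varepsilon V}\le Z\le\tilde Z$. Now use $U\ge\tilde U$.

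(b) The relative entropy equals
$$\tfrac{s^2-1}2\tilde{\mathbb E}\|A\|^2+\tilde{\mathbb E}\big[U(sA)-\tilde U(A)\big]-\dim\mathcal H\,\log s+\log(Z/\tilde Z).$$
The last two terms are nonpositive. For the others use (22), (23) and
$$\tilde{\mathbb E}\|A\|^2\le2\dim\mathcal H\le CN^7T.$$

(c) By the Brascamp–Lieb inequality, the covariance operator of $\tilde{\mathbb P}$ is at most $(1-\lambda)^{-1}$. Let $\mathsf Q$ be its spectral projection on $[0,1-4\lambda]$, of rank $d$. Let $X$ be an independent standard Gaussian in the range of $\mathsf Q$. Put $t=N^{-6}$ and $A_t=A+\sqrt tX$, and write $\mathsf h$ for differential entropy.

The Gibbs variational principle, (22) and (23) give
$$\mathsf h(A_t)-\mathsf h(A)\le\tfrac12(1+\lambda)td+\varepsilon V.$$
For the reverse bound we use the worst noise argument [20]. The left side equals $\mathsf h(X)-\mathsf h(X|A_t)$. With $c_0=1-4\lambda$, the vector $X-\frac{\sqrt t}{t+c_0}\mathsf QA_t$ has covariance at most $c_0/(t+c_0)$. Gaussians maximize entropy at given covariance, so the left side is at least
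$$\tfrac d2\log(1+t/c_0)\ge\tfrac12(1+3\lambda)td.$$
Hence $d/V$ is negligible.

The functionals $F(x)$ have Fourier multipliers bounded by $C/(1+|k|)$, so their norms on $\mathcal H$ are $O_\prec(1)$. The projection $\mathsf Q$ commutes with translations and involves at most $2d$ momenta. The squared norm of $F(x)$ on its range is therefore at most $CL^2d/V$, which is negligible. On the complement the covariance is $1+O(\lambda)$. ∎

## 4 Bounds near the mass shell

### 4.1 Regular fields

Fix an interval $I$ with $|I|\le N^{100}$. Fix a smooth function $0\le\zeta(x_0)\le1$ with $|\zeta'|\le\kappa$, supported in $I$ at distance at least $1/\kappa$ from the ends. Below, $F,F'$ range over the entries of $\omega_1$ and $\xi_1$, and $k'$ is a large absolute constant.

We call $A$ *regular* if (R1) holds on the support of $\zeta$ and the following conditions hold.

**(R2)** For dyadic $\varrho\in[\eta,1]$, the mean of $\zeta F$ on any rectangle with sides $\varrho^{-1}$ along $x_0$ and $\varrho^{-1/2}$ along $x_3$ has modulus at most $\mathfrak l^{k'}\varrho^{3/4}$.

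**(R3)** For $x,x'$ in the support of $\zeta$, consider
$$\omega_2(x),\qquad\xi_2(x),\qquad F(x)F'(x')-\mathbb E_0F(x)F'(x').$$
Their means under common translations along $x_3$ by $[0,\kappa^{-1/2}]$ have modulus at most $\mathfrak l^{k'}\kappa^{1/4}$.

**Lemma 5.** Outside a set of negligible $\tilde{\mathbb P}$ probability, $A+B$ is regular for every $B$ with $\|B\|_I\le\mathfrak l^4$.

*Proof.* The means in (R2) are centered linear functionals. By (10) and Cauchy–Schwarz, their value at $B$ is $O_\prec(\varrho^{3/4}\|B\|_I)$.

By (11) and (13), the derivatives of the means in (R3) are bounded by
$$\mathfrak l^k\kappa^{1/4}\|B\|_I\,\big(1+\sup(|\omega_1|+|\xi_1|)\big).$$
Their expectations are $O_\prec(\lambda)$, by (12) and Theorem 2(c).

Now (8), (9), the moment bounds in the proof of Lemma 2, and Markov's inequality give both conditions for $A$. The same derivative bounds, together with Lemma 2, give them for $A+B$ after increasing $k'$. ∎

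### 4.2 The renormalized resolvent

We work on $\mathbb R\times(\mathbb R/L\mathbb Z)^3$. Let $p_\rho=-i\partial_\rho$, and let
$$h=-\Big(\sum_{j=1}^3\gamma_j\nabla_j\Big)^2\ge p_3^2$$
be the Pauli operator. Put
$$\Xi=\max(|p_0|,h),\quad P_\varrho=1[\Xi\le\varrho],\quad P=P_\kappa,\quad Q=1-P,\quad\pi_\pm=\tfrac12(1\pm\gamma_0).$$
The operator $\Xi$ commutes with $\mathcal P_\mu$ and $\gamma_0$. We have
$$\mathcal P_\mu^{-1}=\frac{1+\mu\gamma_0-\mathsf D}{1-\mu^2+p_0^2+2i\mu p_0+h}.\tag{24}$$
For $\mu,\varrho\in[0,1]$, its norm from $L^2$ to $H^1$ on the subspace $\Xi\ge\varrho$ is at most $C/(1-\mu+\varrho)$.

Let $\mathcal W_1,\mathcal W_2$ be the coefficients of $z,z^2$ in $\mathcal W$ at $\mu=1$, and set $R=\mathcal P_{1-\kappa'}^{-1}$. The following statement involves only the free theory and is proved in Appendix A.

**Lemma 6.** There are real numbers $\sigma_b$, with $|\sigma_b|\le C\mathfrak l$, such that
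$$\pi_+P\,\mathbb E_0[\mathcal W_1R\mathcal W_1]\,P\pi_+=-\sigma_b\pi_+P+O_\prec(\kappa'^{1/2}).\tag{25}$$
Moreover,
$$\sigma_0=\frac{3\log\Lambda}{8\pi^2}+O(1),\qquad\sigma_b-\sigma_0=\frac{\mathcal E(b)}{8\pi^2}+O(\Lambda^{-1}),\qquad\mathcal E(b)=-\frac b2+O\Big(b^2\log\frac2b\Big).\tag{26}$$

Where the interaction is switched off, we replace it by its mean effect on the mass. Define
$$\mathcal M_\mu=\mathcal P_\mu+\zeta\mathcal W+z^2\sigma_b(1-\zeta^2),\qquad\mu(z)=1+\sigma_b\operatorname{Re}z^2-\eta.$$

**Theorem 3.** Suppose that $A$ is regular, or that $\zeta=0$. For $|z|\le3\lambda$ and $0\le\mu\le\mu(z)$, the operator $\mathcal M_\mu:H^1\to L^2$ is invertible, and $\|\mathcal M_\mu^{-1}\|\le\lambda^{-3}$.

*Proof.* If $\mu\le1-\lambda^{1/2}$, use (24) and a Neumann series. Assume therefore that $|\mu-1|\le\lambda^{1/2}$.

*Step 1: reduction to low energy.* The inverse of $Q\mathcal M_\mu Q$ is $Q\mathcal P_1^{-1}+O_\prec(\lambda^{1/2}\kappa^{-2})$. By (14), the Schur complement on the range of $P$ is
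$$\mathcal S=\mathcal P_\mu+zP\zeta\mathcal W_1^{(\mu)}P+z^2Y+O_\prec(\lambda^{5/2}\kappa^{-2}).\tag{27}$$
Here $\mathcal W_1^{(\mu)}$ is the coefficient of $z$ at the given $\mu$, and
$$Y=P\big[\zeta\mathcal W_2+\sigma_b(1-\zeta^2)-\zeta\mathcal W_1Q\mathcal P_1^{-1}\zeta\mathcal W_1\big]P.$$

*Step 2: averaging.* Compressing a function to momenta $|p|\le1/r$ involves only its frequencies below $2/r$. On these frequencies, averaging over an interval of length $r$ has an inverse whose kernel has bounded $L^1$ norm. The norm of the compression is thus at most $C$ times the supremum of the averages. Applying this in $x_0$ and $x_3$, conditions (R2) and (R3) give
$$\|P_\varrho\zeta\mathcal W_1^{(\mu)}P_\varrho\|\prec\varrho^{3/4}\quad(\eta\le\varrho\le1),\qquad\|P\zeta\mathcal W_2P\|\prec\kappa^{1/4}.\tag{28}$$

On the shell $\Xi\sim\varrho\in[\kappa,1]$, the difference $Q\mathcal P_1^{-1}-R$ has norm at most $C\kappa'/[\varrho(\kappa'+\varrho)]$. For $\Xi\le\kappa$ its norm is at most $C/\kappa'$. For $\Xi\ge1$ its norm into $H^1$ is at most $C\kappa'$. Summing over shells with (28), we may replace $Q\mathcal P_1^{-1}$ by $R$ in $Y$, with error $O_\prec(\kappa'^{1/2})$. In particular $\|Y\|\prec1/\kappa'$.

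*Step 3: self-averaging of the second order.* The Mehler formula gives Schwinger's representation
$$R=(1+\mu'\gamma_0-\mathsf D)\int_0^\infty ds\,e^{-s+sb\Sigma}\int_{\mathbb R^4}dy\,k_s(y)\,e^{\mu'y_0}e^{-y\cdot\nabla},\tag{29}$$
where $\mu'=1-\kappa'$, $y_\perp=(y_1,y_2)$ and
$$k_s(y)=\frac{1}{(4\pi s)^2}\frac{bs}{\sinh bs}\exp\Big(-\frac{y_0^2+y_3^2}{4s}-\frac b4\coth(bs)\,y_\perp^2\Big).$$

The part $s<N^{-10}$ has norm $O(N^{-5})$. Since $\mathcal W_1=\mathcal P_1\omega_1+i\gamma\cdot A$, it contributes $O(N^{-2})$ to $Y$. The same holds, mode by mode, for the Gaussian mean.

For the remaining part, both $R$ and $\nabla_\rho R$ have the form $\int K(y)e^{-y\cdot\nabla}dy$, and
$$\int(1+|y|)|K(y)|\,dy\le C\int_{N^{-10}}^\infty(s^{-1}+s^3)e^{-\kappa's}ds\prec\kappa'^{-4}.$$
The unitary $e^{-y\cdot\nabla}$ commutes with $p_3$ and translates multiplication operators by $y$. Thus the random coefficients of $P\zeta\mathcal W_1R\zeta\mathcal W_1P$ are
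$$\zeta(x_0)\zeta(x_0-y_0)F(x)F'(x-y),$$
compressed to $|p_3|\le\sqrt\kappa$.

By (R3) and Step 2, we can replace $FF'$ by its Gaussian mean, with total error $O_\prec(\kappa^{1/4}\kappa'^{-4})=O_\prec(\kappa')$. Since $|\zeta'|\le\kappa$, we can then replace $\zeta(x_0-y_0)$ by $\zeta(x_0)$. The result is $P\zeta^2\mathbb E_0[\mathcal W_1R\mathcal W_1]P$.

The function $\zeta$ commutes with $h$ and $\pi_+$, and the Gaussian mean commutes with $p_0$. Hence (25) yields
$$\|\pi_+(Y-\sigma_bP)\pi_+\|\prec\kappa'^{1/2}.\tag{30}$$

*Step 4: inversion.* Let $m_z=1+z^2\sigma_b$ and $\mathcal S_0=\mathcal P_\mu+z^2\sigma_b$. On the range of $P$,
$$\mathcal S_0^{-1}=\frac{2\pi_++O(\sqrt\kappa)}{(m_z+\mu-ip_0)\,\Delta_z},\qquad\Delta_z=m_z-\mu+ip_0+\frac h{m_z+\mu-ip_0}.$$
We have $\operatorname{Re}\Delta_z\ge\eta+h/3$ and $\operatorname{Im}m_z\prec\eta$. Therefore $\eta+\Xi\prec|\Delta_z|$. With
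$$w=(\eta+\Xi)^{-1/2}(\pi_++\kappa^{1/4}\pi_-),$$
it follows that $\|w^{-1}\mathcal S_0^{-1}w^{-1}\|\prec1$.

Sum (28) over pairs of shells, and use $\lambda^2/\eta\prec1$ and (30). We obtain
$$\|w(\mathcal S-\mathcal S_0)w\|\prec\kappa^{1/4}+\kappa'^{1/2}+\kappa^{1/4}/\kappa'+\lambda^{1/2}\kappa^{-2}\prec\kappa'^{1/2}.$$
A Neumann series gives $\|\mathcal S^{-1}\|\prec1/\eta$, and the theorem follows. ∎

We now return to the original variables. Set
$$\omega^\sharp=1+\zeta(\omega-1),\qquad V_z^\sharp=\big[iz\zeta\gamma\cdot A\,\omega-\zeta'\gamma_0(\omega-1)+z^2\sigma_b(1-\zeta^2)\big](\omega^\sharp)^{-1}.$$
Then $(\mathcal P_\mu+V_z^\sharp)\omega^\sharp=\mathcal M_\mu$, and $V_z^\sharp=iz\gamma\cdot A$ where $\zeta=1$. The resolvent $G_z^\sharp=(\mathsf D+1+V_z^\sharp)^{-1}$ is analytic in $z$. Between functions of compact support,
$$e^{\mu x_0}G_z^\sharp e^{-\mu x_0}=\omega^\sharp\mathcal M_\mu^{-1},\qquad0\le\mu\le\mu(z).\tag{31}$$
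Indeed, an imaginary part of $\mu$ is a unitary conjugation. Thus (31) holds for imaginary $\mu$ and extends analytically across the strip.

## 5 Evaluation of the anomalous gyromagnetic factor

Throughout this section $t=T/2$.

### 5.1 Upper bound on the correlation

**Lemma 7.** $E(b)\ge1+\lambda^2\sigma_b-C\eta$.

*Proof.* Let $\psi=G_Af$, with $\|f\|=1$ and $f$ supported in $x_0\le0$. Put $\Psi(s)=\|1_{x_0\ge s}\psi\|$, so that $\Psi(0)\le1$. For $s>0$ the Dirac equation gives
$$\partial_s(\psi(s),\gamma_0\psi(s))=-2\|\psi(s)\|^2.$$
Hence $2\Psi^2\le-(\Psi^2)'$. In other words, $e^s\Psi(s)$ is nonincreasing for every $A$. This is the bound of Vafa and Witten [16] by the bare mass.

Let $\mu=\mu(\lambda)$. Divide $[0,t-1]$ into $n$ intervals of length $\tau\in[\mathfrak l/\eta,2\mathfrak l/\eta]$. In each interval choose a cutoff $\zeta$ equal to $1$ on a subinterval $[s_1,s_2]$ whose ends are within $3/\kappa$ of the original ends.

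Suppose $A$ is regular for this interval. Let $\chi$ be supported in $[s_1,s_2]$ and equal to $1$ on $[s_1+1,s_2-1]$. Then $\chi\psi=G_\lambda^\sharp\chi'\gamma_0\psi$. At $s=s_2-\mathfrak l$, (31) and Theorem 3 give
$$\Psi(s)\le2\|1_{[s,s+1]}\psi\|\le C\lambda^{-3}\big(e^{-\mu(s-s_1)}\Psi(s_1)+e^{-\mathfrak l}\Psi(s)\big).$$
The last term can be absorbed. Together with monotonicity, this shows that $\Psi$ is multiplied by at most $e^{\mathfrak l-\mu\tau}$ across the interval.

Across any other interval the factor is at most $e^{-\tau}\le e^{C\mathfrak l^6-\mu\tau}$. If $n'(A)$ counts the intervals for which $A$ is not regular, then
$$\Psi(t-1)\le\exp\big(-(\mu-\eta)(t-1)+C\mathfrak l^6n'(A)\big).\tag{32}$$

Let $\mathcal X$ be the set of fields for which the conclusion of Lemma 5 fails on at most $2\varepsilon n$ intervals. Then $\tilde{\mathbb P}(\mathcal X)\ge\frac12$. Since $\sum_I\|B\|_I^2\le2\|B\|^2$,
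$$n'(A)\le2\varepsilon n+2\mathfrak l^{-8}\operatorname{dist}(A,\mathcal X)^2.$$
By (8), $\tilde{\mathbb E}e^{C\mathfrak l^6n'}\le Ce^{\eta t}$.

Finally, (4) is the mean squared Hilbert–Schmidt norm of $1_{[t,t+1]}G_A1_{[-1,0]}$. By interior elliptic regularity, the $H^3$ norm of $\psi$ on $[t,t+1]$ is at most
$$C_{\Lambda,L}(1+\|A\|)^3\Psi(t-1).$$
The embedding of $H^3$ into $L^2$ on this slab is Hilbert–Schmidt, and the moments of $\|A\|$ grow polynomially in $T$. The lemma now follows from (32), Theorem 2(a) and Cauchy–Schwarz. ∎

### 5.2 Lower bound on the correlation

**Lemma 8.** $E(b)\le1+\lambda^2\sigma_b+C\mathfrak l\eta$.

*Proof.* *Step 1: a resolvent for all times.* Divide $[-T,T]$ into intervals with lengths between $N^{99}$ and $N^{100}$. In each choose a cutoff $\zeta_j$ which vanishes within distance $N$ of the ends and equals $1$ beyond distance $2N$. Replace it by $0$ if $A$ is not regular for that interval. Build $\mathcal M_\mu$, $V_z^\sharp$ and $G_z^\sharp$ with $\zeta=\sum\zeta_j$.

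Take a partition of unity $\sum\chi_j^2=1$ in time, with $|\chi_j'|\le C/N$, such that each $\chi_j$ meets only its own $\zeta_j$. Assign the cutoff $0$ to the two outer half-lines. Let $\mathcal M_{\mu,j}$ be the operator built with $\zeta_j$ alone. By Theorem 3,
$$\sum_j\chi_j\mathcal M_{\mu,j}^{-1}\chi_j$$
is a two-sided inverse of $\mathcal M_\mu$ up to an error $C\lambda^{-3}/N$. Thus $\|\mathcal M_\mu^{-1}\|\le C\lambda^{-3}$, and (31) remains valid.

*Step 2: removal of the poles.* Set
$$W_z=1_{[-T,T]}(iz\gamma\cdot A-V_z^\sharp),\qquad K_z=W_zG_z^\sharp1_{[-T,T]}.$$
The function $W_z$ is bounded by $C(1+|A|)$ and vanishes where $\zeta=1$. By Lemma 5 and Markov's inequality, with $\tilde{\mathbb P}$ probability at least $9/10$,
$$\sup_{|z|\le3\lambda}\int|W_z|^5\le N^{-80}T,\qquad\sup|A|\le T.$$
Fix such an $A$.

The kernel of $(1-\nabla^2)^{-5/2}$ is bounded on the diagonal. The Araki–Lieb–Thirring inequality therefore gives
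$$\|W(1-\nabla^2)^{-1/2}\|_{S^5}^5\le C\int|W|^5.$$
By (31),
$$\|e^{\mu x_0}K_ze^{-\mu x_0}\|_{S^5}^5\le N^{-70}T,\qquad0\le\mu\le\mu(z).\tag{33}$$

We recall two facts about the regularized determinant [19]. On $S^5$, both $\det_5(1+K)$ and $\det_5(1+K)(1+K)^{-1}$ are entire. Their norms are at most $\exp(C(1+\|K\|_{S^5}^5))$.

Choose a normalized spatial spinor $\varphi$ with $h\varphi=0$ and $\gamma_0\varphi=\varphi$. Put $f_0=1_{[-1,0]}\varphi$ and $f_1=1_{[t,t+1]}\varphi$. The function
$$\mathcal F(z)=e^{(1+z^2\sigma_b)t}\,{\det}_5(1+K_z)\,\big(f_1,G_z^\sharp(1+K_z)^{-1}f_0\big)$$
is analytic for $|z|\le3\lambda$. Conjugation by $e^{\mu(z)x_0}$ leaves the determinant unchanged. Thus (31) and (33) give
$$\log|\mathcal F(z)|\le2\eta t.$$
At $z=0$ the theory is free, and $|\mathcal F(0)|=(1-e^{-1})^2$.

*Step 3: subharmonicity.* The function $v=2\eta t-\log|\mathcal F|$ is nonnegative and superharmonic on the disc, with $v(0)\le3\eta t$. Use its Riesz representation.

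Harnack's inequality bounds the harmonic part on $|z|\le2\lambda$. For the potential part, let $\mathsf g$ be the Green function of the disc. Its mean in the first variable over the segment $\lambda[1,1+N^{-20}]$ is at most $C\mathfrak l\,\mathsf g(0,z')$, uniformly in the pole $z'$.

The mean of $v$ on this segment is therefore at most $C\mathfrak l\eta t$. Hence
$$|\mathcal F(s\lambda)|\ge e^{-C\mathfrak l\eta t}$$
for at least nine tenths of the values $s\in[1,1+N^{-20}]$.

For $z=s\lambda$, the operator $G_z^\sharp(1+K_z)^{-1}$ in $\mathcal F$ is the inverse of $\mathsf D+1+V_z^\sharp+W_z$. This agrees with $G_{sA}^{-1}$ on $[-T,T]$, and it has a real mass close to $1$ outside. Both inverses remain bounded under exponential weights of slope $1/2$. By the resolvent identity, their matrix elements between $f_1$ and $f_0$ differ by at most $CTe^{-3T/4}$.

Using (33) to bound the determinant from above, we conclude that
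$$|(f_1,G_{sA}f_0)|\ge\exp\big(-(1+\lambda^2\sigma_b+C\mathfrak l\eta)t\big).\tag{34}$$

*Step 4: return to the interacting measure.* By Fubini's theorem, there is a fixed $s$ for which (34) has $\tilde{\mathbb P}$ probability at least $\frac12$. Let $\mathcal Y$ be the corresponding set of fields $sA$. For any measure $\nu$, the relative entropy $\mathsf H$ satisfies
$$\nu(\mathcal Y)\log(1/\mathbb P(\mathcal Y))\le\mathsf H(\nu|\mathbb P)+\log2.$$
Theorem 2(b) gives $\mathbb P(\mathcal Y)\ge\frac14e^{-2N^{-10}T}$. Since $\mathcal C_T(b)\ge\int\mathbb P(dA)|(f_1,G_Af_0)|^2$, the lemma follows. ∎

### 5.3 Proof of Theorem 1

Lemmas 7 and 8 apply both at $b=0$ and at $\alpha^\theta\le b\le1$. They give
$$|E(b)-1-4\pi\alpha\sigma_b|\le C\alpha^{1+3\theta}.$$
With (26) and $\Lambda\ge\alpha^{-1}$, this proves (6). It follows that
$$\mathfrak a(b)=\big(1+O(\alpha^{1-\theta})\big)\,\frac\alpha{2\pi}\left[1+O\Big(b\log\frac2b\Big)+O\Big(\frac{\alpha^{2\theta}}b\Big)\right].$$
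Since $b\ge\alpha^\theta$, this is (7). ∎

## Appendix A. Proof of Lemma 6

*Elimination of the corrector.* We have $\mathcal W_1=\mathcal P_1\omega_1+i\gamma\cdot A$ and $\mathcal P_1=R^{-1}-\kappa'\gamma_0$. Therefore
$$\begin{aligned}\mathcal W_1R\mathcal W_1={}&-\gamma\cdot A\,R\,\gamma\cdot A+i\gamma\cdot A\,\omega_1-i\kappa'\gamma\cdot A\,R\gamma_0\omega_1\\&+\mathcal P_1\omega_1\big[\omega_1+R(i\gamma\cdot A-\kappa'\gamma_0\omega_1)\big].\end{aligned}$$
The second term has mean zero by (12), and $\|\pi_+P\mathcal P_1\|\le C\sqrt\kappa$.

From (24) and $[\nabla_\rho,e^{ikx}]=ik_\rho e^{ikx}$ we obtain
$$\|Re^{ikx}P\|\le\frac C{1+|k|}\Big(1+\frac1{\kappa'+|k_0|+k_3^2}\Big).$$
This remains true with a constant matrix inserted after $R$. Each $\omega_1$ supplies a further factor $C/(1+|k|)$. Summing against $V^{-1}|k|^{-2}$, the last two terms contribute $O_\prec(\kappa')$ to (25).

*The self-energy.* It remains to compress
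$$V^{-1}\sum_k|k|^{-2}\,\gamma_\rho e^{-ikx}Re^{ikx}\gamma_\rho$$
to the range of $\pi_+P$. For $b>0$ we have $\kappa<2b$. This range then lies in the lowest Landau level with $\Sigma=1$, where $e^{-y_\perp\cdot\nabla}$ compresses to $e^{-by_\perp^2/4}$.

In (29), the terms with one spatial Dirac matrix from $\mathsf D$ have no $\pi_+\pi_+$ block. The map $X\mapsto\gamma_\rho X\gamma_\rho$ multiplies $1,\Sigma,\gamma_0,\gamma_0\Sigma$ by $4,0,-2,2$, respectively. After the Gaussian integration in $y$, the compression is the multiplier
$$V^{-1}\sum_k|k|^{-2}\Phi_b(k+p,\mu'),$$
where $|p|\le2\sqrt\kappa$, $p_\perp=0$, and
$$\Phi_b(k,\mu)=2\int_0^\infty ds\,\big[1+(1-\mu+ik_0)e^{-2bs}\big]e^{-sd-s_bk_\perp^2},\tag{35}$$
$$d=1-\mu^2+k_0^2+2i\mu k_0+k_3^2,\qquad s_b=\frac{1-e^{-2bs}}{2b}.$$
For $b=0$ the same formula holds with $s_b=s$ and without the restriction $p_\perp=0$.

Since $c\min(s,1)\le s_b\le s$, we have
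$$|\Phi_b(k,\mu')|\le\frac{C\kappa'^{-1}}{1+|k|},\qquad|\partial_k\Phi_b(k,\mu')|\le\frac{C\kappa'^{-2}}{(1+|k|)^2}.$$
Setting $p=0$ and replacing the sum by an integral thus costs $O_\prec(\kappa'^{-2}(\sqrt\kappa+L^{-1}))$.

To let $\mu'\to1$, write $e^{-s_bk_\perp^2}=\mathsf Ee^{-sX}$, where $X/2b$ is a Poisson variable of mean $k_\perp^2/2b$. For $b=0$ put $X=k_\perp^2$. Then
$$\Phi_b=2\,\mathsf E\left[\frac1{d+X}+\frac{1-\mu+ik_0}{d+X+2b}\right].\tag{36}$$
For $\frac12\le\mu\le1$,
$$|d+X|\ge|d|\ge c(1-\mu+|k_0|+k_3^2).$$
Also $\operatorname{Re}(d+X)\ge k^2/4$, except with probability $Ce^{-ck^2}$. Hence
$$|\partial_\mu\Phi_b|\le C\big((1+|k|)^{-2}+e^{-ck^2}|d|^{-2}\big).$$
The integral of this bound against $|k|^{-2}$ over $|k|\le\Lambda$ is at most $C\mathfrak l+C(1-\mu)^{-1/2}|\log(1-\mu)|$. Integrating in $\mu$ proves (25), with
$$\sigma_b=\int_{|k|\le\Lambda}\frac{d^4k}{(2\pi)^4}\frac{\Phi_b(k,1)}{k^2}.$$
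This number is real by the symmetry $k_0\mapsto-k_0$.

*Evaluation.* We have
$$\operatorname{Re}\Phi_0(k,1)=\frac{2k^2+4k_0^2}{|k|^4+4k_0^2},$$
which gives the first formula in (26). The variable $X$ has mean $k_\perp^2$ and variance $2bk_\perp^2$. A Taylor expansion in (36) therefore gives
$$|\Phi_b-\Phi_0|\le C\big((1+|k|)^{-3}+e^{-ck^2}|d|^{-1}\big).$$
Thus $|\sigma_b|\le C\mathfrak l$, and the cutoff can be removed from $\sigma_b-\sigma_0$ with error $O(1/\Lambda)$.

Insert a convergence factor $e^{-\epsilon s}$ in (35), and write $k^{-2}=\int_0^\infty e^{-s'k^2}ds'$. The Gaussian integral in $k$ gives the integrand
$$\frac1{8\pi^2}\frac{(1+ue^{-2bs})\,e^{-us}}{(s+s')(s_b+s')},\qquad u=\frac s{s+s'}.$$
Subtract its value at $b=0$, change variables from $s'$ to $u$, and let $\epsilon\to0$. This yields $\mathcal E(b)/8\pi^2$, the formula of [5].

Finally, with $y=bs$ and $w=s_b/s$, the bracket in (5) equals
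$$\frac{u\,[\,e^{-2y}-1+(1+u)(1-w)\,]}{1-u(1-w)}=-u(1-u)y+O\big(uy\min(y,1)\big).$$
The first term integrates to $-b/2$. The error is at most
$$Cb\int_0^1\min(b/u,1)\,du\le Cb^2\log(2/b).\qquad∎$$
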